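# Canonical bases and KLR-algebras in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the theorem of Varagnolo–Vasserot and Rouquier on canonical bases and KLR-algebras to positive characteristic, with an explicit bound on the product of the exceptional primes which depends only on the height. The bound is doubly exponential. We prove that its order of magnitude is optimal, already for trees.

## 0. Introduction and notation

Khovanov and Lauda conjectured in [KL1] that the indecomposable projective modules over their algebras give Lusztig's canonical basis. Varagnolo and Vasserot [VV], and independently Rouquier [R2], proved this over a field of characteristic zero. This paper measures how much of that hypothesis is needed.

Let $\Gamma$ be a quiver without loops, with vertex set $I$, and let $\nu\in\mathbb NI$ have height $d$. Call a prime $p$ *exceptional* for $\nu$ if the statement fails in weight $\nu$ in characteristic $p$. Let $N_\nu$ be the product of the exceptional primes. We prove in Theorem 2.1 that, for every quiver,
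$$N_\nu\leqslant 4^{\,d^3\,d!}.$$
In particular the theorem of [VV] holds in weight $\nu$ as soon as $p>4^{d^3d!}$. There is a finer bound for each element of the dual canonical basis.

This bound has the right order of magnitude. Let $N(d)$ be the maximum of $N_\nu$ over all quivers and all weights of height $\leqslant d$. We prove in Theorem 5.1 that there is a constant $c>0$ such that, for large $d$,
$$\exp(d^{\,cd})\leqslant N(d)\leqslant\exp(d^{\,d}).$$
The lower bound is reached on trees, where every prime between $5$ and $d^{cd}$ is exceptional in height $\leqslant d$.

We also find one fixed tree for which each prime factor $\geqslant5$ of $2^n+j$ is exceptional in height $O(\log n+\log|j|)$. For instance, a Mersenne prime $p\geqslant7$ is exceptional in height $O(\log\log p)$. So the *largest* exceptional prime is doubly exponential too, provided that Cramér's conjecture holds or that there are infinitely many Mersenne primes. This last consequence is the only conditional statement in the paper.

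Here is the earlier work on the question. Kleshchev and Ram conjectured that Dynkin quivers have no exceptional primes [KR2]. Williamson disproved this [W1]; see also [M] for the relation with parity sheaves. He then used Euler classes to produce torsion primes for Schubert varieties which are exponential in the rank [W2]. See [BT], [H] for recent work on such torsion. In the other direction, Fiebig bounded the exceptional primes for Lusztig's character formula by estimating determinants [F], and Section 2 follows the same principle. To our knowledge, no explicit bound was known for KLR-algebras, and earlier constructions do not reach primes beyond the exponential of a polynomial in the height. Section 4 extends the idea behind the homogeneous modules of [KR1]. The table of digits in Lemma 3.7(b) is borrowed from Brauer's addition chains [Br].

We end with some notation. All modules are graded. The symbol $\mathbf k$ denotes an arbitrary field, and $\mathcal A=\mathbb Z[q,q^{-1}]$. The constants implied by $O(\cdot)$ are absolute. A homomorphism of free Abelian groups of finite rank, or a bilinear form on such a group, *degenerates at $p$* if its rank drops modulo $p$. Equivalently, its cokernel has $p$-torsion. An element of a ring degenerates at $p$ if multiplication by it does.

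## 1. Reminder on KLR-algebras

This section fixes the conventions, which are those of [VV, sec. 3.3], and lists the results that we quote.

**1.1. The ring $R_\nu$.** Let $h_{ij}$ be the number of arrows $i\to j$. Set $Q_{ii}=0$ and
$$Q_{ij}(u,v)=(v-u)^{h_{ij}}(u-v)^{h_{ji}},\qquad i\neq j.$$
Let $I^\nu$ be the set of words $\mathbf i=(i_1,\dots,i_d)$ with sum $\nu$. The ring $R_\nu$ is generated by orthogonal idempotents $1_{\mathbf i}$ with sum $1$ and by elements $x_1,\dots,x_d,\tau_1,\dots,\tau_{d-1}$. The $x_k$ commute with each other and with the $1_{\mathbf i}$. We have $\tau_l1_{\mathbf i}=1_{s_l\mathbf i}\tau_l$, and $\tau_k\tau_l=\tau_l\tau_k$ if $|k-l|>1$. The remaining relations are
$$
\begin{aligned}
\tau_l^21_{\mathbf i}&=Q_{i_li_{l+1}}(x_l,x_{l+1})1_{\mathbf i},\\
(\tau_lx_k-x_{s_l(k)}\tau_l)1_{\mathbf i}&=\delta_{i_l,i_{l+1}}(\delta_{k,l+1}-\delta_{k,l})1_{\mathbf i},\\
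(\tau_{l+1}\tau_l\tau_{l+1}-\tau_l\tau_{l+1}\tau_l)1_{\mathbf i}&=\delta_{i_l,i_{l+2}}\frac{Q_{i_li_{l+1}}(x_{l+2},x_{l+1})-Q_{i_li_{l+1}}(x_l,x_{l+1})}{x_{l+2}-x_l}1_{\mathbf i}.
\end{aligned}\tag{1.1}
$$
The degrees of $x_k$ and $\tau_l1_{\mathbf i}$ are $2$ and $-i_l\cdot i_{l+1}$, where $i\cdot i=2$ and $i\cdot j=-h_{ij}-h_{ji}$ for $i\neq j$.

Reversing an arrow between $i$ and $j$ amounts to changing the sign of $\tau_l1_{\mathbf i}$ whenever $(i_l,i_{l+1})=(i,j)$. So $R_\nu$ does not depend on the orientation.

Choose a reduced expression for each $w\in\mathfrak S_d$ and let $\tau_w$ be the corresponding product. The elements $\tau_wx_1^{n_1}\cdots x_d^{n_d}1_{\mathbf i}$ form a $\mathbb Z$-basis of $R_\nu$ [R1, thm. 3.7]. We write $R_{\nu,\mathbf k}=\mathbf k\otimes R_\nu$.

**1.2. The polynomial representation.** The ring $R_\nu$ acts faithfully on $F=\bigoplus_{\mathbf i}F_{\mathbf i}$, where $F_{\mathbf i}=\mathbb Z[x_1,\dots,x_d]$; see [R1, prop. 3.12]. The map $\tau_l:F_{\mathbf i}\to F_{s_l\mathbf i}$ is
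$$f\mapsto\frac{s_lf-f}{x_l-x_{l+1}}\quad\text{if }i_l=i_{l+1},\qquad f\mapsto(x_l-x_{l+1})^{h_{i_li_{l+1}}}\,s_lf\quad\text{otherwise}.\tag{1.2}$$
The $\mathfrak S_d$-invariants of $\bigoplus_{\mathbf i}\mathbb Z[x_1,\dots,x_d]1_{\mathbf i}$ form a central subring $S$. Let $S^+$ be its part of positive degree, and set
$$C=F/S^+F=\bigoplus_{\mathbf i}C_{\mathbf i}.$$
The ring $C_{\mathbf i}$ is the tensor product of the coinvariant rings of the groups $\mathfrak S_{\nu_i}$. Thus $C$ is free of rank $d!$ over $\mathbb Z$. In $C_{\mathbf i}$ the monomials of degree $>\binom d2$ vanish, and $x_l^{\nu_{i_l}}=0$.

**1.3. Simple modules and the canonical basis.** Let ${}_{\mathcal A}\mathbf f$ be Lusztig's integral form of the negative half of the quantum group. Let $\mathcal B_\nu$ be its canonical basis in weight $\nu$, and write
$$\theta_{\mathbf i}=\theta_{i_1}\cdots\theta_{i_d}=\sum_{b\in\mathcal B_\nu}m_{\mathbf i,b}(q)\,b.$$
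Let $m_b$ be the largest coefficient of the Laurent polynomials $m_{\mathbf i,b}$, $\mathbf i\in I^\nu$. Let $K(R_{\nu,\mathbf k})$ be the Grothendieck group of finitely generated projective modules. We use the following facts.

(a) The simple $R_{\nu,\mathbf k}$-modules are finite dimensional, absolutely simple and killed by $S^+$. There is an $\mathcal A$-linear isomorphism $\gamma_{\mathbf k}:{}_{\mathcal A}\mathbf f_\nu\to K(R_{\nu,\mathbf k})$ taking $\theta_{\mathbf i}$ to $[R_{\nu,\mathbf k}1_{\mathbf i}]$. See [KL1], [KL2], [B, sec. 3].

(b) Each simple module $L$ has an extremal word. This is a word $\mathbf j=j_1^{a_1}\cdots j_r^{a_r}$ such that $1_{\mathbf j}L$ has graded dimension $[a_1]!\cdots[a_r]!$, up to a power of $q$. See [KL1, sec. 3.2], [K, sec. 2].

(c) The map $\gamma_{\mathbb Q}$ takes $\mathcal B_\nu$ to the classes of the indecomposable projective modules, one for each orbit of the grading shift [VV, thm. 4.5].

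Let $L_b$ be the top of the projective module of class $\gamma_{\mathbb Q}(b)$. The graded dimension of $1_{\mathbf i}L_b$ is $m_{\mathbf i,b}$. A *reduction* of $L_b$ is a module $\mathbf k\otimes\Lambda_b$, where $\Lambda_b\subset L_b$ is a graded $R_\nu$-stable lattice.

If $e\in R_{\nu,\mathbb Q}$ is a primitive homogeneous idempotent, then $e(\mathbb Q\otimes F)\neq0$ by faithfulness. Hence $e(\mathbb Q\otimes C)\neq0$ by Nakayama's lemma. So, up to a shift, each $L_b$ is a subquotient of $\mathbb Q\otimes C$. In particular
$$\sum_{b\in\mathcal B_\nu}\dim L_b\leqslant d!.\tag{1.3}$$

**1.4. Lemma.** *The class of a reduction of $L_b$ does not depend on the lattice. Statement 1.3(c) holds over $\mathbf k$ if and only if the reductions of all the $L_b$, $b\in\mathcal B_\nu$, are simple.*

*Proof.* The graded dimension of Hom gives a perfect pairing $\langle\,,\rangle$ between the Grothendieck groups of projective and of finite dimensional modules. By 1.3(a), the indecomposable projectives and their tops give dual bases. Now $\langle\gamma_{\mathbf k}(\theta_{\mathbf i}),\mathbf k\otimes\Lambda_b\rangle$ is the graded dimension of $1_{\mathbf i}L_b$ for every $\mathbf k$, and the $\theta_{\mathbf i}$ span over $\mathbb Q(q)$. Hence $\langle\gamma_{\mathbf k}(b'),\mathbf k\otimes\Lambda_b\rangle=\delta_{b,b'}$. Both claims follow. $\square$

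So $p$ is exceptional for $\nu$ if and only if some simple $R_{\nu,\mathbb Q}$-module has a non-simple reduction over $\mathbb F_p$.

## 2. The upper bound

In this section we express the simplicity of a reduction as a rank condition on an integer matrix with small entries. This gives our first main result.

**2.1. Theorem.** *Let $\Gamma$ be any quiver without loops, and let $\nu$ have height $d$.*

*(a) If $b\in\mathcal B_\nu$ and $p>4^{d^3m_b}$, the reductions of $L_b$ in characteristic $p$ are simple.*

*(b) We have $N_\nu\leqslant4^{d^3d!}$. Over any field $\mathbf k$ whose characteristic does not divide $N_\nu$, the map $\gamma_{\mathbf k}$ takes $\mathcal B_\nu$ to the classes of the indecomposable projective modules, up to shifts.*

**2.2. The matrix $G_b$.** By 1.3(b) there is a word $\mathbf j$ such that the lowest degree component of $1_{\mathbf j}L_b$ is a line $\mathbb Qv$. Let $\phi$ be the linear form on $L_b$ which takes $v$ to $1$ and kills all other homogeneous components of the spaces $1_{\mathbf i}L_b$.

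Let $\mathcal M$ be the finite set of basis elements $\tau_wx_1^{n_1}\cdots x_d^{n_d}1_{\mathbf i}$ with $\sum n_k\leqslant\binom d2$. The other basis elements act by zero on $L_b$. Set
$$G_b=\bigl(\phi(\sigma'\sigma v)\bigr)_{\sigma',\sigma\in\mathcal M}.$$

**2.3. Lemma.** *(a) The entries of $G_b$ are integers of absolute value at most $4^{d^3-d^2}$.*

*(b) The reductions of $L_b$ over $\mathbf k$ are simple if and only if $G_b$ has rank $\dim L_b$ over $\mathbf k$.*

*Proof.* Assume that $\lambda=\phi(\sigma'\sigma v)$ is nonzero. Then $\sigma'\sigma$ lies in $1_{\mathbf j}R_\nu1_{\mathbf j}$ and has degree zero, so $\sigma'\sigma v=\lambda v$. Since $L_b$ is a subquotient of $\mathbb Q\otimes C$, the number $\lambda$ is an eigenvalue of $\sigma'\sigma$ on $C_{\mathbf j}$. Hence it is an eigenvalue of $\sigma'\sigma$ on the homogeneous polynomials in $F_{\mathbf j}$ of some degree $n\leqslant\binom d2$. A rational eigenvalue of an integer matrix is an integer.

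The product $\sigma'\sigma$ contains at most $d^2-d$ factors $x_k$ and at most $d^2-d$ factors $\tau_l$. It is nonzero on $C$, where $(x_l-x_{l+1})^{2d}=0$. So every exponent $h_{ij}$ that it involves through (1.2) is less than $2d$.

Apply the factors one by one to a polynomial of degree $n$. All the intermediate degrees are at most
$$\tbinom d2+(d^2-d)+2d(d^2-d)\leqslant2d^3\leqslant4^d.$$
Use as a norm the sum of the absolute values of the coefficients. Each $x_k$ has norm $1$. A divided difference takes a monomial of degree $n'$ to a signed sum of at most $n'$ monomials. The second operator in (1.2) has norm at most $2^{2d}$. So each factor $\tau_l$ multiplies the norm by at most $4^d$, and $|\lambda|\leqslant4^{d(d^2-d)}$. This proves (a).

Let $\Lambda=R_\nu v$. It is a lattice, and $\phi(\Lambda)=\mathbb Z$ by (a). Let $K$ be the largest submodule of $\mathbf k\otimes\Lambda$ killed by $\phi$. The rank of $G_b$ over $\mathbf k$ is the codimension of $K$. A graded submodule which is not killed by $\phi$ contains $v$, hence is the whole module. So $K$ is the unique maximal submodule, and (b) follows. $\square$

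**2.4.** *Proof of Theorem 2.1.* Each vector $\sigma v$ lies in one homogeneous component of some $1_{\mathbf i}L_b$. Each linear form $\phi\circ\sigma'$ is supported on one such component. So $G_b$ is block diagonal, with one block for each component. By Lemma 2.3(b) for $\mathbf k=\mathbb Q$, the rank $m$ of a block is the dimension of its component.

Choose a nonzero minor of size $m$ in each block. Since $m\leqslant d!\leqslant4^{d^2}$, its absolute value is at most
$$(m\,4^{d^3-d^2})^m\leqslant4^{d^3m}.$$
If a reduction of $L_b$ in characteristic $p$ is not simple, then $p$ divides one of these minors. As $m\leqslant m_b$, this gives (a).

By Lemma 1.4, the integer $N_\nu$ divides the product of these minors over all blocks and all $b$. So (b) follows from (1.3). $\square$

## 3. Products of linear forms

This section does not involve KLR-algebras. We construct short products of linear forms which degenerate at very large primes.

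**3.1. Systems.** A *system* is a finite sequence whose terms are distinct variables and linear forms. Each form is a sum of one, two or three distinct variables which precede it. The *length* is the number of terms. An *incidence* is a pair consisting of a form and one of its variables. The *width* is the largest number of incidences separated by a cut of the sequence into an initial and a final part.

Let $Y$ be the set of variables, and let $E$ be the product of the forms in the ring
$$A=\mathbb Z[Y]/(y^2;\,y\in Y).$$
We say that the system degenerates at $p$ if $E$ does. Let $\int f$ be the coefficient of $\prod_{y\in Y}y$ in $f$. The pairing $\int ff'$ on $A$ is perfect.

**3.2. Programs.** For positive rationals set $s\,\|\,t=st/(s+t)$. A *program* of length $m\geqslant1$ is a sequence $t_0=1,t_1,\dots,t_m$, with an expression
$$t_k=t_i+t_j\quad\text{or}\quad t_k=t_i\,\|\,t_j,\qquad i,j<k,$$
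for each $k>0$. Its *width* is the maximum, over $k$, of the number of indices $i\leqslant k$ used after step $k$. It *reaches* $p$ if $p$ divides the numerator of $t_m$ in lowest terms.

**3.3. Proposition.** *Suppose that a program of length $m$ and width $\omega$ reaches an odd prime $p$. Then some system of length $O(m)$ and width $O(\omega)$ degenerates at $p$.*

The proof is given in Section 3.6.

**3.4. Blocks.** A *block* is a system with $n\geqslant0$ disjoint quadruples of variables $(y_a,y'_a,z_a,z'_a)$, such that $E$ is fixed by each involution $(y_a\,y'_a)(z_a\,z'_a)$ and the number of forms is $|Y|-2n-1$. The variables outside the quadruples are called *ports*. Set
$$V=\bigotimes_{a=1}^n\bigl(\mathbb Z(y_a-y'_a)\oplus\mathbb Z(z_a-z'_a)\bigr)\subset A.$$
Each port $u$ defines a symmetric bilinear form $[u](v,v')=\int uvv'E$ on $V$. We use two operations on blocks.

(S) Given a set $U$ of one or two ports, add a variable $u$ and the form $u+\sum_{u'\in U}u'$. The bilinear forms of the old ports are unchanged, and $[u]=\sum_{u'\in U}[u']$.

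(G) Given two blocks with ports $u$ and $u'$, concatenate them and add the form $u+u'$. The new group is $V\otimes V'$. For degree reasons, a port $a$ of the first block gets the bilinear form $[a]\otimes[u']$, and a port $a'$ of the second gets $[u]\otimes[a']$.

**3.5. Lemma.** *There is a block with $n=1$ and ports $\alpha,\alpha',\beta$ whose quadratic forms, evaluated at $v=c_1(y-y')+c_2(z-z')$, are*
$$[\alpha]=-4c_1^2,\qquad[\alpha']=-4c_2^2,\qquad[\beta]=-4(c_1+c_2)^2.$$

*Proof.* Start with the ports $\alpha,\alpha',\beta_0$ and
$$E=(\alpha+z+z')(\alpha'+y+y')(\beta_0+y+z)(\beta_0+y'+z').$$
Then $[\alpha](v,v)$ is the coefficient of $yy'zz'$ in $(z+z')(y+y'+z+z')v^2$. Since $(z+z')(z-z')=0$, we may replace $v^2$ by $c_1^2(y-y')^2=-2c_1^2yy'$. We get $-4c_1^2$. The port $\alpha'$ is treated in the same way.

Next, $[\beta_0](v,v)$ is the coefficient of $yy'zz'$ in $(y+z)(y'+z')v^2$. Since $(y+z)(y-z)=(y'+z')(y'-z')=0$, we may replace $v$ by $(c_1+c_2)(y-y')$. We get $-2(c_1+c_2)^2$.

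Finally, use (S) to make a copy of $\beta_0$, and use it again to add this copy to $\beta_0$. This gives $\beta$. $\square$

**3.6.** *Proof of Proposition 3.3.* We may assume that each $t_k$ with $k<m$ is used later. Set $J_m=\{m\}$. For $k<m$, let $J_k$ be the set of indices $\leqslant k$ used after step $k$. Then $k\in J_k$ and $|J_k|\leqslant\omega$.

By descending induction on $k$ we construct a block with distinct ports $u_l$, $l\in J_k$, and a vector $\eta\in\mathbb Q\otimes V$, such that $G=\sum_{l\in J_k}t_l[u_l]$ satisfies
$$G(\eta,V)\subset\mathbb Z,\qquad G(\eta,\eta)=(-4)^{-n}/t_m.\tag{3.1}$$
Here $n$ is the number of quadruples. For $k=m$ take one variable $u_m$, no form, and $\eta=1/t_m$. Now we pass from $k$ to $k-1$. By *adding a port $u$ to $u_i$* we mean applying (S) to $\{u,u_i\}$, or to $\{u\}$ if there is no $u_i$ yet, and calling the new port $u_i$.

Assume that $t_k=t_i+t_j$. Add $u_k$ to $u_i$, and then to $u_j$. The form $G$ does not change, so we keep $\eta$.

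Assume that $t_k=t_i\,\|\,t_j$. Apply (G) to $u_k$ and the port $\beta$ of a new copy of the block in Lemma 3.5. Add $\alpha$ to $u_i$, and then $\alpha'$ to $u_j$. The new form is
$$G'=\sum_{l\in J_k,\ l\neq k}t_l[u_l]\otimes[\beta]+[u_k]\otimes\bigl(t_i[\alpha]+t_j[\alpha']\bigr).$$
Let $c=(t_j,t_i)/(t_i+t_j)$, and let $\lambda$ be the linear form $c_1+c_2$. We have
$$\lambda(c)=1,\qquad[\beta](c,\cdot)=-4\lambda,\qquad\bigl(t_i[\alpha]+t_j[\alpha']\bigr)(c,\cdot)=-4t_k\lambda.$$
So $\eta'=-\frac14\,\eta\otimes c$ satisfies $G'(\eta',\cdot)=G(\eta,\cdot)\otimes\lambda$, and (3.1) holds again.

For $k=0$ we get the integral form $G=[u_0]$. It degenerates at $p$. Indeed, otherwise we would have $G(\eta,\cdot)=G(\eta_0,\cdot)$ for some $\eta_0\in\mathbb Z_{(p)}\otimes V$. Then $G(\eta,\eta)=G(\eta,\eta_0)$ would lie in $\mathbb Z_{(p)}$, against (3.1).

Append the form $u_0$ to the block. For the resulting system, $E$ has degree $|Y|-2n$, and $G$ is the restriction of $\int ff'E$ to $V$. Decompose $A[1/2]$ according to the degree and the eigenvalues of the $n$ involutions. Then $V[1/2]$ is the summand of degree $n$ on which each involution acts by $-1$. It is orthogonal to all other summands for $\int ff'E$. So the system degenerates at $p$.

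List the variables and forms in the order of their creation. Each step adds a bounded number of terms, and each variable occurs in at most four forms. At each stage, the only existing variables which occur in later forms are the $u_l$, $l\in J_k$. This gives the bounds on the length and the width. $\square$

**3.7. Lemma.** *Let $p\geqslant5$ be a prime.*

*(a) If $p$ divides $2^n+j$, with $n\geqslant2$ and $0<|j|\leqslant2^{n-1}$, then $p$ is reached by a program of width $O(1)$ and length $O(\log n+\log|j|)$.*

*(b) The prime $p$ is reached by a program of length $O(\log p/\log\log p)$.*

*Proof.* By doubling and adding, a term can be multiplied by a positive integer $r$ in $O(\log 2r)$ steps and bounded width. The same holds for division by $r$, because $(t/a)\,\|\,(t/a')=t/(a+a')$.

(a) Set $\psi(\rho)=(1+\rho)/(1-\rho)$. For $|\rho|<1$ we have
$$\psi(\rho^2)=\tfrac12\bigl(\psi(\rho)+\psi(-\rho)\bigr),\qquad\psi(-\rho^2)=2\bigl(\psi(\rho)\,\|\,\psi(-\rho)\bigr),$$
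$$\psi(\rho/2)=\tfrac13+\tfrac89\bigl(\psi(\rho)\,\|\,3\bigr).$$
Start with the pair $\psi(\pm1/2)=3^{\pm1}$ and follow the binary digits of an integer $n'\geqslant1$. In $O(\log 2n')$ steps and bounded width we get the pair
$$\psi(\pm2^{-n'})=\Bigl(\frac{2^{n'}+1}{2^{n'}-1}\Bigr)^{\pm1}.$$
Let $e\geqslant0$ be minimal with $2^e\geqslant|j|$, and take $n'=n-e$. If $p$ divides $2^{n'}-1$, we stop at $\psi(-2^{-n'})$. Otherwise we stop at
$$(2^e+j)\,\psi(2^{-n'})+(2^e-j)=\frac{2(2^n+j)}{2^{n'}-1},$$
where a zero summand is omitted.

(b) Let $\kappa\geqslant4$ be a power of $2$, and set $k=\kappa^2$. For an integer $0\leqslant\delta<k$, put $a=(k+\delta)/3$ and
$$f_\delta(t)=\frac{k-\kappa-a}{a}+\Bigl(\frac\kappa a\ \Big\|\ \Bigl(t+\frac{a+1-\kappa}{a}\Bigr)\Bigr).$$
The three constants are positive. Computing them for all $\delta$ takes $O(k\log k)$ steps. After that, each application of some $f_\delta$ takes three steps. A direct computation gives
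$$\frac1{1+f_\delta(t)}=\frac1k\Bigl(\frac1{1+t}+\frac{k+\delta}3\Bigr).$$
Hence $t=f_{\delta_{\ell-1}}\circ\cdots\circ f_{\delta_0}(1)$ satisfies
$$\frac1{1+t}=\sigma+\frac1{3k^\ell}\sum_{i=0}^{\ell-1}\delta_ik^i,$$
where $\sigma\in\mathbb Z[1/6]$ does not depend on the $\delta_i$. Take $\ell$ minimal with $k^\ell\geqslant p$. We can choose the digits $\delta_i$ so that the right hand side is $1$ modulo $p$. Then $p$ divides the numerator of $t$.

The length is $3\ell+O(k\log k)$. It remains to take for $\kappa$ the least power of $2$ which is $\geqslant\max\{4,(\log p)^{1/4}\}$. $\square$

## 4. Simple modules attached to systems

In this section we turn a system into a simple module over the KLR-algebra of a tree. We first work with an auxiliary acyclic quiver, which is then mapped to the tree.

**4.1. A simple module for acyclic quivers.** Assume that $I$ is totally ordered and that each arrow goes from a larger vertex to a smaller one. For $\mathbf i\in I^\nu$ set
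$$\varepsilon_{\mathbf i}=\prod_{k<l}(x_l-x_k)^{h_{i_ki_l}}\in C_{\mathbf i}.$$
For $\mathbf k$ a field or $\mathbb Z$, let $M_{\mathbf k}$ be the quotient of $\mathbf k\otimes C$ by the sum of the annihilators of the $\varepsilon_{\mathbf i}$ in the rings $\mathbf k\otimes C_{\mathbf i}$.

**4.2. Lemma.** *The group $M_{\mathbf k}$ is a quotient module of $\mathbf k\otimes C$. It is simple if $\mathbf k$ is a field.*

*Proof.* Let $f\in\mathbf k\otimes C_{\mathbf i}$. If $i_l=i_{l+1}$, then $\varepsilon_{\mathbf i}$ is fixed by $s_l$, so it commutes with $\tau_l$. Otherwise (1.2) gives
$$\varepsilon_{s_l\mathbf i}\,\tau_lf=(x_{l+1}-x_l)^{h_{i_{l+1}i_l}}\,s_l(\varepsilon_{\mathbf i}f).\tag{4.1}$$
This proves the first claim.

Let $\mathbf j\in I^\nu$ be the weakly increasing word. Then $\varepsilon_{\mathbf j}=1$, so $M_{\mathbf k}\neq0$. If $i_l<i_{l+1}$, then $\tau_l$ acts on $C_{\mathbf i}$ as $s_l$. Hence $\mathbf k\otimes C_{\mathbf j}$ generates $\mathbf k\otimes C$.

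Suppose that $\varepsilon_{\mathbf i}f\neq0$. If $i_l>i_{l+1}$, the exponent in (4.1) is zero. So, by sorting $\mathbf i$, we find a nonzero element of $\mathbf k\otimes C_{\mathbf j}$ in the submodule generated by $f$. Now $\mathbf k\otimes C_{\mathbf j}$ is simple over a tensor product of nil-Hecke algebras [KL1, sec. 2.2]. Thus $f$ generates $\mathbf k\otimes C$. $\square$

**4.3. Cells.** Now let $\Gamma$ be any quiver with at most one edge between two vertices. Fix $\mathbf i\in I^\nu$. Consider a partition of $\{1,\dots,d\}$ into subsets with at most three elements, on each of which $\mathbf i$ is constant. These subsets are the *cells*, the value of $\mathbf i$ on a cell is its *colour*, and a cell with one element is a *pin*. We order the cells by their least elements.

The partition is *separated* if, for any cells $c<c'$ of the same colour, there are six pins $\{k\}$ with $\max c<k<\min c'$ whose colours are adjacent to that colour.

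Let $D$ be the quotient of $\mathbb Z[x_1,\dots,x_d]$ by the symmetric polynomials without constant term in the variables of each cell. Set
$$\varepsilon=\prod(x_l-x_k)\in D.$$
The product is over the pairs $k<l$ such that $i_k$, $i_l$ are adjacent and the cell of $k$ is larger than the cell of $l$.

**4.4. Lemma.** *If the partition is separated and $\varepsilon$ degenerates at $p$, then $p$ is exceptional for $\nu$.*

*Proof.* Let $\tilde\Gamma$ be the quiver whose vertices are the cells, with one arrow $c'\to c$ whenever $c<c'$ have adjacent colours. Let $\tilde R$ be its KLR ring in weight $\sum|c|\,c$. We apply Section 4.1 to it.

For the word of $\tilde\Gamma$ given by the partition, the ring and the element of Section 4.1 are $D$ and $\varepsilon$. The module $M_{\mathbb Z}$ is a lattice in the simple module $M_{\mathbb Q}$. The surjection $\mathbb F_p\otimes M_{\mathbb Z}\to M_{\mathbb F_p}$ is not injective, because $\varepsilon$ degenerates at $p$. So $\mathbb F_p\otimes M_{\mathbb Z}$ is not simple. By Lemma 1.4, it suffices to define an action of $R_\nu$ on $M_{\mathbb Z}$ with the same image as $\tilde R$.

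Let $\mathbf c$ be a word of $\tilde\Gamma$ with $1_{\mathbf c}M_{\mathbb Z}\neq0$, that is, with $\varepsilon_{\mathbf c}\neq0$. Let $c<c'$ be cells of the same colour, and let $l$, $l'$ be positions of $c$, $c'$ in $\mathbf c$. Consider the six pins given by the separation condition. The variable at the position of a pin is zero in $C_{\mathbf c}$. So each of these pins placed before $l$ contributes a factor $x_l$ to $\varepsilon_{\mathbf c}$, and each one placed after $l'$ contributes a factor $-x_{l'}$. Since $x_l^3=x_{l'}^3=0$, at least two of them are placed after $l$ and before $l'$. Thus $l'\geqslant l+3$.

This has two consequences. First, the cells of a given colour occur in increasing order, so $\mathbf c$ is determined by its word of colours. Second, among three consecutive letters of $\mathbf c$, two are equal if and only if they have the same colour.

Change the orientation of $\tilde\Gamma$ to the one induced from $\Gamma$, as in Section 1.1. For $\mathbf i'\in I^\nu$, let $1_{\mathbf i'}$ act on $M_{\mathbb Z}$ as the sum of the $1_{\mathbf c}$ over the words with colours $\mathbf i'$. Let $x_k$, $\tau_l$ act as in $\tilde R$. Each relation in (1.1) involves at most three consecutive letters. So, by the second consequence, this is a graded action of $R_\nu$. By the first, it has the same image as $\tilde R$. $\square$

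**4.5. The trees $T_g$.** Let $T_g$ be the tree with a centre $0$ and $g$ legs. Each leg consists of an *inner* vertex, adjacent to $0$, and an *outer* vertex, adjacent to the inner one.

**4.6. Proposition.** *Suppose that a system of length $m$ and width $\omega$ degenerates at $p\geqslant5$. Then $p$ is exceptional for a weight of $T_{\omega+42}$ of height $O(m)$.*

*Proof.* We build a word with a separated partition, and then compute $\varepsilon$. We write the word as a sequence of names of cells.

*Step 1.* Reserve $42$ legs, and distribute their inner vertices into seven words $P_1,\dots,P_7$ of length six. Set
$$\Omega=P_1\,0\,P_2\,0\cdots0\,P_7.$$
Every letter of every copy of $\Omega$ will be a pin.

Read the system from left to right. Each incidence $\iota$ takes one of the other $\omega$ legs when its variable is read, and releases it when its form is read. This is possible by the definition of the width. Attach to $\iota$ three cells $u_\iota,v_\iota,w_\iota$ with two elements each. The colour of $u_\iota$ and $w_\iota$ is the inner vertex of the leg, and the colour of $v_\iota$ is the outer one.

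Attach to each variable $y$ a cell $y$ of colour $0$ with two elements. Attach to each form $e$ with $r$ variables a cell $e$ of colour $0$ with $r$ elements. Replace the terms $y$ and $e$ of the system by the segments
$$y\,\Bigl(\prod_\iota u_\iota\Bigr)\,y\,\Bigl(\prod_\iota v_\iota u_\iota\Bigr),\qquad\Bigl(\prod_\iota w_\iota v_\iota\Bigr)\,e\,\Bigl(\prod_\iota w_\iota\Bigr)\,e^{r-1},$$
where $\iota$ runs over the incidences of $y$, respectively of $e$. After the segment of each form, insert six more segments. Each of them has one new pin for each leg just released, coloured by its inner vertex. Finally, insert a copy of $\Omega$ between any two consecutive segments. The resulting word has length $O(m)$.

The partition is separated:

- between two cells of colour $0$ there is a whole word $P_t$;
- between two cells coloured by the same inner vertex there are six pins of colour $0$;
- between two cells coloured by the same outer vertex there are the six pins inserted when the leg was released.

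*Step 2.* Two cells with adjacent colours span disjoint intervals, unless they are consecutive in the chain $y<u_\iota<v_\iota<w_\iota<e$ of an incidence $\iota=(y,e)$. In that case exactly one pair contributes to $\varepsilon$: the first element of the larger cell and the last element of the smaller one.

For a cell $\{k<l\}$ of type $y$, $u_\iota$, $v_\iota$ or $w_\iota$, denote the element $x_l=-x_k$ of $D$ by the name of the cell. Its square is zero. Set $z_e=-x_{\min e}$. Then
$$\varepsilon=\prod_{\iota=(y,e)}(y+u_\iota)(u_\iota+v_\iota)(v_\iota+w_\iota)(w_\iota+z_e).$$

Let $B$ be a commutative ring and let $y\in B$ have square zero. The ideal generated by $y+u$ in $B[u]/(u^2)$ is free of rank one over $B$, and $u$ acts on it as $y$. We use this to eliminate $u_\iota$, $v_\iota$, $w_\iota$ in turn. Further, the coinvariant ring of a cell $e$ with $r$ elements is free over $\mathbb Z[z_e]/(z_e^r)$. So there is a positive integer $\mu$ such that, over any field, the rank of $\varepsilon$ is $\mu$ times the rank of
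$$\bigotimes_eg_e,\qquad g_e=\prod_{y\text{ in }e}(z_e+y)\in\operatorname{End}_A\bigl(A[z_e]/(z_e^r)\bigr).$$
Here $A$ is the ring of the system, and the tensor product is over $A$.

Over $A[1/6]$, the $j$-th elementary symmetric function of the variables of the form $e$ is $e^j/j!$. So the matrix of $g_e$ is $e$ times a matrix with an entry equal to $1$. Row and column operations bring $g_e$ to the shape $(e)\oplus g'_e$. Hence, after inverting $6$, the cokernel of $E=\prod e$ is a direct summand of the cokernel of $\bigotimes g_e$. Thus $\varepsilon$ degenerates at $p$, and Lemma 4.4 applies. $\square$

## 5. The lower bound

We now combine Sections 3 and 4 to obtain our second main result.

**5.1. Theorem.** *There are absolute constants $c,c'>0$ and $g\in\mathbb N$ with the following properties.*

*(a) For large $d$, every prime $p$ with $5\leqslant p\leqslant d^{cd}$ is exceptional for a weight of $T_d$ of height $\leqslant d$.*

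*(b) For large $d$ we have $\exp(d^{cd})\leqslant N(d)\leqslant\exp(d^d)$.*

*(c) Let $n\geqslant2$ and $0<|j|\leqslant2^{n-1}$. Every prime factor $\geqslant5$ of $2^n+j$ is exceptional for a weight of $T_g$ of height at most $c'(\log n+\log|j|)$.*

*Proof.* Part (c) follows from Lemma 3.7(a) and Propositions 3.3 and 4.6.

The width of a program is at most its length. So Lemma 3.7(b) and the same propositions show that each prime $p\geqslant5$ is exceptional with both the height and the number of legs in $O(\log p/\log\log p)$. If $c$ is small, $d$ is large and $p\leqslant d^{cd}$, both are at most $d$. Unused legs do not change $R_\nu$. This proves (a).

The upper bound in (b) follows from Theorem 2.1 and Stirling's formula. The tree $T_d$ has at most $2^{3d+1}$ weights of height $\leqslant d$. By (a) and Chebyshev's estimate, the sum of the numbers $\log N_\nu$ over these weights is at least $d^{cd}/2$ for large $d$. So one of them is at least $2^{-3d-2}d^{cd}$. Replacing $c$ by $c/2$ gives the lower bound. $\square$

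**5.2. Corollary.** *Let $p(d)$ be the largest prime which is exceptional for a weight of $T_g$ of height $\leqslant d$. Then $\log\log p(d)\leqslant d\log d$ for large $d$.*

*Suppose that there is an $a>0$ such that, for infinitely many $n$, some prime lies within $n^a$ of $2^n$. Then there is a $c''>0$ such that $\log\log p(d)\geqslant c''d$ for infinitely many $d$. If the hypothesis holds for all large $n$, the conclusion holds for all large $d$.*

*Proof.* The first claim follows from Theorem 5.1(b). By Theorem 5.1(c), for large $n$ a prime within $n^a$ of $2^n$ is exceptional in height at most $c'(a+1)\log n$. Its iterated logarithm is $\log n+O(1)$. $\square$

**5.3. Remarks.** (a) The hypothesis of Corollary 5.2 holds for infinitely many $n$ if there are infinitely many Mersenne primes. It holds for all large $n$ under Cramér's conjecture that the gap after a prime $p$ is $O(\log^2p)$.

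(b) Theorem 5.1(b) determines the order of magnitude of $\log\log N(d)$ unconditionally. For the largest exceptional prime we fall short of this in two ways. The doubly exponential lower bound needs a hypothesis on the distribution of primes, and it differs from the upper bound by a factor $\log d$ in the second exponent.

(c) The trees that we use are wild. We prove no lower bound for Dynkin quivers.
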